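\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,upgreek}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
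\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{On the de Almeida--Thouless Line in Diluted Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the replica symmetric phase of the Viana--Bray spin glass in a random external field. The mean degree, the temperature and the symmetric law of the couplings are arbitrary, and the field may have any integrable law with a nonnegative characteristic function, for instance a centered Gaussian one. We show that the replica symmetric functional has a unique minimizer, and that its minimum is the limiting free energy if and only if the de Almeida--Thouless condition holds at this minimizer. For bounded couplings, the same dichotomy holds in every sufficiently weak field, including a constant one. The proof has two parts. An entropy balance in a planted model reduces the problem to the sign of the one-step complexity at Parisi parameter one. A Fourier representation of this complexity then rules out a discontinuous transition before the linear instability.
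\end{abstract}

\tableofcontents

\section{Introduction}

A basic question about a spin glass is where its replica symmetric solution is correct. For the Sherrington--Kirkpatrick (SK) model, de Almeida and Thouless \cite{AT} predicted that the answer is a linear stability condition, which traces a curve in the plane of temperature and field. Toninelli \cite{Ton} proved that the solution fails beyond this curve. The converse is harder, since linear stability does not exclude a discontinuous transition, and such transitions occur in many other models. It was proved by Chen \cite{Chen} for centered Gaussian fields and by Lopatto \cite{Lop} for constant fields. Both proofs use the Parisi formula and the characterization of its minimizer \cite{AC,JT}, which reduce the question to an inequality in one real variable.

The diluted counterpart of the SK model is the Viana--Bray model \cite{VB} on a sparse Erd\H{o}s--R\'enyi graph. Here the stability condition goes back to Thouless \cite{Tho}, and it concerns the growth of the spin glass susceptibility on the limiting tree. We refer to \cite{CCCST} for a rigorous bifurcation analysis on trees and to \cite{PPR,PRR} for the predictions on random graphs. In zero field, Guerra and Toninelli \cite{GT} reached the predicted threshold. More generally, Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ} located the end of the replica symmetric phase for a large class of models with trivial cavity messages. In these cases the replica symmetric value is an annealed one.

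In a field the cavity messages are random, the annealed value is wrong, and less is known. The replica symmetric formula for diluted models with nontrivial messages was proved at high temperature or on subcritical graphs by Talagrand \cite[Chapter 6]{Tal}, Panchenko \cite{Pan14}, and Biswas, Chen and Sen \cite{BCS}. These regimes come from a contraction estimate or from the finiteness of the limiting tree, and they stop short of the predicted line. Recently, the M\'ezard--Parisi formula was established in \cite{OAI,Pan26}. It expresses the free energy as an infimum over hierarchical order parameters of all depths, but it does not say when the replica symmetric one attains the infimum.

In this paper, we prove that the de Almeida--Thouless condition is the exact criterion for the Viana--Bray model in a Gaussian field, at every mean degree and every temperature. Our argument covers a large class of other fields, and it does not use the M\'ezard--Parisi formula.

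\subsection{Main results}

We write $\pi(c)$ for a Poisson random variable with mean $c$. Fix $d>0$ and symmetric random variables $J$ and $h$ with $\E|J|+\E|h|<\infty$ and $\P(J\ne0)>0$. For $\sigma\in\{-1,1\}^N$, let
\begin{equation}\label{ham}
H_N(\sigma)=\sum_{k\le \pi(dN/2)}J_k\sigma_{I(k,1)}\sigma_{I(k,2)}+\sum_{i\le N}h_i\sigma_i,
\qquad F_N=\frac1N\log\sum_\sigma e^{H_N(\sigma)}.
\end{equation}
Here $J_k$ and $h_i$ are copies of $J$ and $h$, the indices are uniform on $[N]=\{1,\dots,N\}$, and all variables are independent. The model at inverse temperature $\beta$ is obtained by replacing $(J,h)$ with $(\beta J,\beta h)$. The symmetry of $h$ is no restriction, since flipping each spin by an independent random sign preserves the law of the couplings. In particular, a constant field $h_0$ corresponds to $h=\pm h_0$.

Put $\vt=\tanh J$ and $\vt_k=\tanh J_k$. For a sequence $x=(x_k)$ in $[-1,1]$, define
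\begin{gather*}
Z_v(x)=\sum_{s=\pm1}e^{hs}\prod_{k\le\pi(d)}\cosh(J_k)(1+\vt_kx_ks),\qquad Z_e(x)=\cosh(J)(1+\vt x_1x_2),\\
T(x)=\tanh\Big(h+\sum_{k\le\pi(d)}\tanh^{-1}(\vt_kx_k)\Big).
\end{gather*}
Let $\lambda$ be a symmetric probability measure on $[-1,1]$, and let $m=(m_k)$ be i.i.d.\ samples from it. The distributional operator and the replica symmetric functional are
\[
\T(\lambda)=\text{law of }T(m),\qquad \cP(\lambda)=\E\log Z_v(m)-\frac d2\,\E\log Z_e(m).
\]
To state the stability condition at a fixed point $\lambda$ of $\T$, consider the \emph{chain} of length $n$. This is the random measure on $\{-1,1\}^{n+1}$ proportional to
\begin{equation}\label{chain}
\prod_{k=0}^n(1+m_k\sigma_k)\prod_{k=1}^ne^{J_k\sigma_{k-1}\sigma_k}.
\end{equation}
With the covariance taken under this measure, set
\[
\Lambda(\lambda)=d\,\limsup_{n\to\infty}\big(\E\,\cov(\sigma_0,\sigma_n)^2\big)^{1/n}.
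\]
The de Almeida--Thouless condition is $\Lambda(\lambda)\le1$. The covariance is explicit. If $u(J,y)=\tanh^{-1}(\vt\tanh y)$, $y_0=\tanh^{-1}m_0$ and $y_k=\tanh^{-1}m_k+u(J_k,y_{k-1})$, then
\begin{equation}\label{covformula}
\cov(\sigma_0,\sigma_n)=\sech^2(y_n)\prod_{k=1}^n\partial_yu(J_k,y_{k-1}).
\end{equation}

\begin{theorem}[Free energy]\label{thm1}
Assume that
\begin{equation}\label{pd}
\E\cos(\omega h)\ge0\quad\text{for all }\omega\in\R.
\end{equation}
Then the following statements hold.
\begin{enumerate}
\item The functional $\cP$ has a unique minimizer $\lambda$, and $\T(\lambda)=\lambda$.
\item If $\Lambda(\lambda)\le1$, then $\lim_{N\to\infty}\E|F_N-\cP(\lambda)|=0$.
\item If $\Lambda(\lambda)>1$, then $\limsup_{N\to\infty}\E F_N<\cP(\lambda)$.
\end{enumerate}
\end{theorem}

Condition \eqref{pd} does not depend on the temperature. Our second result removes it when the field is weak.

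\begin{theorem}[Weak fields]\label{thm2}
For every $M<\infty$ there exists $\delta=\delta(M)>0$ with the following property. If $d\le M$, $|J|\le M$ and $\E|h|\le\delta$, then every minimizer $\lambda$ of $\cP$ is a fixed point of $\T$ and satisfies statements 2 and 3 of Theorem \ref{thm1}.
\end{theorem}

We comment on the scope of these theorems. Statements 2 and 3 will be proved for every fixed point of $\T$. Since $\cP$ is always an upper bound, a fixed point with $\Lambda\le1$ is automatically a minimizer. Statement 3 needs no assumption on the field. We do not prove statement 2 for a constant field of arbitrary strength. We also do not show that the boundary of $\{\Lambda\le1\}$ is a single curve.

The main work is in statement 2. The cavity method predicts that the replica symmetric solution is correct unless the one-step equations at Parisi parameter one have a solution of negative complexity \cite{KMRSZ,MM}. The first half of our proof makes this rigorous (Theorem \ref{thm:lower}). As in \cite{CKPZ}, we apply the Aizenman--Sims--Starr scheme \cite{ASS} to a planted model, with a few spins revealed \cite{Mon}. The ordinary planted model is far from the true one when a field is present, so we plant conditionally on the local structure of the graph, an idea used in \cite{BC,DSS}. We then need the law of a newly added edge or vertex in this model, and we identify it from the rate at which entropy changes under random deletions.

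The second half shows that no solution of negative complexity exists when $\Lambda<1$ (Proposition \ref{prop:stable}). The unknown is now a probability measure on a square, and not a single overlap. We follow the complexity along the segment from the trivial solution to a given one. Its third derivative along this segment has no evident sign, but a Fourier representation shows that its fourth derivative does, and this is enough. Fourier transforms of symmetric densities are a familiar tool in coding theory \cite{RU}. What we exploit is that the Poisson degree and \eqref{pd} keep the Fourier weights positive in a field.

\subsection{Structure of the paper}
Section \ref{sec:ex} applies the results to specific fields. Section \ref{sec:op} studies the replica symmetric and one-step operators, proves statements 1 and 3, and establishes the sign of the complexity. In Section \ref{sec:tree} we compute the entropy of the Gibbs measure on a thinned tree. Section \ref{sec:fe} derives the lower bound on the free energy, and Section \ref{sec:proofs} completes the proofs.

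\section{Examples}\label{sec:ex}

The next proposition, proved in Section \ref{sec:proofs}, shows that both alternatives in our theorems occur in a nonzero field.

\begin{prop}\label{prop:ex}
Let $\lambda$ be a minimizer of $\cP$.
\begin{enumerate}
\item We have $\Lambda(\lambda)\le d\,\E\vt^2$.
\item If $h$ is centered Gaussian with variance $s^2>0$, then $\Lambda(\lambda)\le\sqrt{2/\uppi}\,d\,\E|J|/s$.
\item If $\E J^2<\infty$ and $d\,\E\vt^2>1$, then $\limsup_N\E F_N<\cP(\lambda)$ whenever $\E|h|$ is small enough.
\end{enumerate}
\end{prop}

\subsection{Gaussian and related fields}
Condition \eqref{pd} holds for every symmetric infinitely divisible law, for the difference of two i.i.d.\ variables, and for mixtures of such laws. This includes Gaussian and Laplace fields, as well as fields of this kind acting on a random subset of the sites.

Consider a Gaussian field of variance $s^2$, and couplings with $\E J^2<\infty$ and $d\,\E\tanh^2(\beta J)>1$. By Proposition \ref{prop:ex}, the replica symmetric formula fails for small $s$ and holds for large $s$. Theorem \ref{thm1} decides every intermediate $s$. If $s\ge\sqrt{2/\uppi}\,d\,\E|J|$, the formula holds at all temperatures. In that case the ground state energy per spin converges to $\lim_{\beta\to\infty}\beta^{-1}\min\cP_\beta$, where $\cP_\beta$ is the functional for $(\beta J,\beta h)$.

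\subsection{Constant field}
Let $J$ be bounded, and suppose that $d\,\E\tanh^2(\beta_cJ)=1$ for some $\beta_c<\infty$. Fix any $\beta_0>\beta_c$. For all sufficiently small constant fields, Theorem \ref{thm2} applies on the whole interval $0<\beta\le\beta_0$. By Proposition \ref{prop:ex}, the formula holds at $\beta_c$ and fails at $\beta_0$. Thus the de Almeida--Thouless condition gives the exact phase boundary in a neighborhood of the critical point.

\section{The distributional operators}\label{sec:op}

We use $\sH$, $\sI$ and $\sD$ for entropy, mutual information and relative entropy. Constants $C$ may depend on the model and may change from line to line. The vertex and the $\pi(d)$ edges appearing in $Z_v$ are called the \emph{star}. By the Mecke formula \cite{LP}, the expectation of a sum over these edges equals $d$ times the expected contribution of one additional independent edge. If the additional edge carries the magnetization $x'$, then
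\begin{equation}\label{add}
Z_v(x)\text{ is multiplied by }Z_e(T(x),x').
\end{equation}
Finally, we write $\psi(\omega)=\E\cos(\omega h)$.

\subsection{Existence and uniqueness of the minimizer}

\begin{prop}\label{prop:min}
The functional $\cP$ attains its minimum, and every minimizer is a fixed point of $\T$. Under \eqref{pd}, the minimizer is unique.
\end{prop}

\begin{proof}
Existence follows from weak continuity and compactness. For signed measures $\gamma,\gamma'$ on $[-1,1]$, let
\[
[\gamma,\gamma']=\iint\E\log(1+\vt mm')\,\gamma(\dd m)\gamma'(\dd m')=-\sum_{k\ge1}\frac{\E\vt^{2k}}{2k}\int m^{2k}\dd\gamma\int m^{2k}\dd\gamma'.
\]
For $\lambda_\eps=(1-\eps)\lambda_0+\eps\lambda_1$ and $p(\eps)=\cP(\lambda_\eps)$, the Mecke formula and \eqref{add} give
\[
p'(\eps)=d\,[\T(\lambda_\eps)-\lambda_\eps,\lambda_1-\lambda_0].
\]
If $\lambda_0$ is a minimizer and $\lambda_1=\T(\lambda_0)$, then $p'(0)\ge0$ forces all even moments of $\lambda_0$ and $\lambda_1$ to agree. Both measures are symmetric, so they coincide.

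Now assume \eqref{pd}, and let $\lambda_0\ne\lambda_1$ be two minimizers. Write $u_k=\tanh^{-1}(\vt_km_k)$. Up to a quadratic polynomial in $\eps$, $p(\eps)$ equals $\E\log\cosh(h+\sum_{k\le\pi(d)}u_k)$. The characteristic function of $h+\sum_ku_k$ is $\psi e^{-A_\eps}$, where $A_\eps(\omega)=d\,\E(1-\cos\omega u_1)$ is affine in $\eps$. From
\begin{equation}\label{logcosh}
\log\cosh y=\int_\R\frac{1-\cos\omega y}{2\omega\sinh(\uppi\omega/2)}\,\dd\omega
\end{equation}
we obtain
\[
p^{(4)}(\eps)=-\int_\R\frac{\psi\,e^{-A_\eps}(A_1-A_0)^4}{2\omega\sinh(\uppi\omega/2)}\,\dd\omega<0.
\]
The inequality is strict because $\psi e^{-A_0}\not\equiv\psi e^{-A_1}$ for distinct fixed points. Since $p(0)=p(1)$ and $p'(0)=p'(1)=0$, Hermite interpolation gives $p(\eps)-p(0)=p^{(4)}(\xi)\eps^2(1-\eps)^2/24<0$ for $0<\eps<1$ and some $\xi=\xi(\eps)$. This contradicts minimality.
\end{proof}

\subsection{The one-step functional}

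From now on, $\lambda$ is a fixed point of $\T$, so that $\lambda((-1,1))=1$. For a probability measure $\zeta$ on $[-1,1]^2$, let $(m_k,x_k)$ be i.i.d.\ samples from $\zeta$, and let $\E_x$ denote the expectation over the $x_k$ given everything else. We use the bound of Franz and Leone \cite{FL}, in the form given by Panchenko and Talagrand \cite{PT}: for every $\zeta$ and $0<\gamma\le1$,
\begin{equation}\label{FL}
\limsup_{N\to\infty}\E F_N\le\frac1\gamma\,\E\log\E_xZ_v(x)^\gamma-\frac d{2\gamma}\,\E\log\E_xZ_e(x)^\gamma.
\end{equation}
First moments of $J$ and $h$ suffice here, by truncation. The choice $x=m$ gives $\limsup_N\E F_N\le\min\cP$.

Let $\phi(y)=y\log y-y+1$, $Y_v=Z_v(x)/Z_v(m)$ and $Y_e=Z_e(x)/Z_e(m)$. Define
\[
\B(\zeta)=\E\phi(Y_v)-\frac d2\,\E\phi(Y_e),\qquad \int g\,\dd(\U\zeta)=\E\,Y_v\,g(T(m),T(x)).
\]
Let $\M(\lambda)$ be the set of $\zeta$ under which $m$ has law $\lambda$ and $\E[x\,|\,m]=m$. On this set $\E_xY_v=\E_xY_e=1$, so $\phi(y)$ may be replaced by $y\log y$, and $\U$ maps $\M(\lambda)$ to itself. In the language of physics, $\U\zeta=\zeta$ is the one-step equation at Parisi parameter one, and $-\B$ is the complexity. The trivial solution $\zeta_0$ is the law of $(m,m)$.

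For $\zeta\in\M(\lambda)$, the R\'enyi divergence $(\gamma-1)^{-1}\log\E_xY^\gamma$ increases to $\E_xY\log Y$ as $\gamma\uparrow1$. Hence the right side of \eqref{FL} is $\cP(\lambda)-(1-\gamma)(\B(\zeta)+o(1))$, and
\begin{equation}\label{unstable}
\B(\zeta)>0\ \text{ for some }\zeta\in\M(\lambda)\quad\Longrightarrow\quad\limsup_{N\to\infty}\E F_N<\cP(\lambda).
\end{equation}

An element of $\M(\lambda)$ describes a noisy observation. A spin $\sigma$ with prior mean $m$ produces the output $x$ with law $\frac{1+x\sigma}{1+m\sigma}\zeta(\dd x\,|\,m)$, and $x$ is then its posterior mean. Suppose that each leaf of the star, or each endpoint of the edge, is observed in this way. Then $Y_v$, respectively $Y_e$, is the density of the joint law of the outputs relative to their law when the central vertex, respectively edge, is removed. Thus both terms of $\B$ are relative entropies.

We will expand them when observations are rare. For a set $A$ of available observations, let $e(A)$ be the relative entropy computed from those in $A$. If observation $i$ is made with probability $\eps c_i$, independently of the others, the average of $e$ is
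\begin{equation}\label{expand}
\eps\sum_ic_ie(i)+\eps^2\sum_{i<j}c_ic_j\big(e(i,j)-e(i)-e(j)\big)+O(\eps^3).
\end{equation}
Removing the center splits the graph into branches. If $i$ and $j$ lie in different branches, the bracket in \eqref{expand} is their mutual information. The terms involving a single branch cancel in $\B$. Indeed, the star has $d$ branches on average and the edge has two, and by \eqref{add} a branch of the star sees all the others as one vertex whose magnetization has law $\lambda$. In our applications the error term is integrable, since $e$ is at most twice the sum of $|J|$ over the central edges and the number of available observations has all moments.

\subsection{Instability beyond the line}

Let $\TT$ be the Galton--Watson tree with root $o$ and offspring $\pi(d)$, marked with independent fields and couplings. By Kolmogorov's theorem, we can attach magnetizations $(m_w)$ to its vertices so that $m_w$ is obtained from those of the children of $w$ through $T$, and those in each generation are i.i.d.\ with law $\lambda$ given the part of the tree above it. Let $\mu$ be the Markov field whose restriction to the first $n$ generations is the Ising measure with $1+m_w\sigma_w$ in place of $e^{h_w\sigma_w}$ in generation $n$. Let $\TT^e$ consist of two independent copies of $\TT$, with roots $1$ and $2$ joined by an edge. Let $\mu^e$ be the product of their Markov fields, reweighted by $e^{J\sigma_1\sigma_2}$.

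By the Mecke formula, the spins along a typical path form the chain \eqref{chain}. Hence
\[
\chi_n:=d^n\,\E\,\sI(\sigma_0;\sigma_n)=\E\sum_{|w|=n}\sI_\mu(\sigma_o;\sigma_w).
\]
We put $\chi=\sum_{n\ge0}\chi_n$.

\begin{prop}\label{prop:nec}
If $\Lambda(\lambda)>1$, then $\limsup_N\E F_N<\cP(\lambda)$.
\end{prop}

\begin{proof}
By \eqref{unstable}, it suffices to show that $\B\le0$ on $\M(\lambda)$ implies $\Lambda(\lambda)\le1$. Fix $0<z<1$ and $n\ge1$. Sample $\sigma$ from $\mu$, and reveal each spin in generation $l\le n$ independently with probability $\eps z^l$. Let $x$ be the conditional mean of $\sigma_o$ under $\mu$ given the revealed spins. The law $\zeta$ of $(m_o,x)$ belongs to $\M(\lambda)$, and \eqref{expand} gives
\[
\B(\zeta)=\frac{\eps^2}2\sum_{l,l'=0}^nz^{l+l'}(\chi_{l+l'+2}-\chi_{l+l'+1})+O(\eps^3).
\]
Let $q_k=z^k\#\{(l,l')\in\{0,\dots,n\}^2:l+l'=k\}$. Since $\B(\zeta)\le0$, summation by parts yields
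\[
\sum_{k\ge0}(q_{k-1}-q_k)\chi_{k+1}\le0.
\]
For $k>n$ the coefficient is nonnegative. For $k\le n$ it equals $z^{k-1}(k-z(k+1))$, which does not depend on $n$ and is at least $z^{k-1}$ once $k\ge(1+z)/(1-z)$. Letting $n\to\infty$, we get $\sum_kz^k\chi_k<\infty$. Pinsker's inequality gives $\cov(\sigma_0,\sigma_k)^2\le2\,\sI(\sigma_0;\sigma_k)$, so $\Lambda(\lambda)\le1/z$ for every $z<1$.
\end{proof}

\subsection{Absence of a discontinuous transition}

In this subsection $J$ is bounded. Fix $\zeta\in\M(\lambda)$ and set
\[
\zeta_\eps=(1-\eps)\zeta_0+\eps\zeta,\qquad b(\eps)=\B(\zeta_\eps),\qquad0\le\eps\le1.
\]

\begin{lemma}\label{lem:ends}
We have $b(0)=b'(0)=0$. If $\U\zeta=\zeta$, then $b'(1)=0$. If $\chi<\infty$, then $b''(0)\le0$.
\end{lemma}

\begin{proof}
Let $\mathfrak e(\zeta,\zeta')$ be the value of $\E Y_e\log Y_e$ when the two pairs have laws $\zeta$ and $\zeta'$, extended bilinearly. By \eqref{add}, an additional edge with the pair $(m',x')$ multiplies $Y_v$ by a factor $Y_e$ whose first pair is $(T(m),T(x))$. After averaging over $x'$, the term $Y_vY_e\log Y_v$ is the same whether $(m',x')$ has law $\zeta$ or $\zeta_0$. The Mecke formula therefore gives
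\[
b'(\eps)=d\,\mathfrak e(\U\zeta_\eps-\zeta_\eps,\zeta-\zeta_0),
\]
which proves the first two claims.

Observe both end spins of the chain of length $n$ through $\zeta$, using the prior means $m_0$ and $m_n$. Let $w_n$ be the expected mutual information between the two outputs. By \eqref{expand}, $b''(0)=d^2w_2-dw_1$, and by data processing, $d^nw_n\le\chi_n$.

Delete one edge of a chain of length $k+l+1$, leaving independent chains of lengths $k$ and $l$. In the first one, let $m$ be the mean of the spin next to the deleted edge, and let $x$ be its conditional mean given the output. Denote the law of $(m,x)$ by $\zeta^{(k)}$, and define $(m',x')$ in the second chain in the same way. Restoring the edge changes the law of the outputs by the density $(1+\vt xx')/(1+\vt mm')$. With $f(y)=(1+y)\log(1+y)$, it follows that
\begin{align*}
w_{k+l+1}&=\E\,\frac{f(\vt xx')-f(\vt xm')-f(\vt mx')+f(\vt mm')}{1+\vt mm'}\\
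&=\sum_{i\ge2}\sum_{j\ge0}\frac{\E(-\vt)^{i+j}}{i(i-1)}\int(x^i-m^i)m^j\,\dd\zeta^{(k)}\int(x^i-m^i)m^j\,\dd\zeta^{(l)}.
\end{align*}
All coefficients are nonnegative, so $w_{k+1}^2\le w_1w_{2k+1}$ by the Cauchy--Schwarz inequality. If $w_1=0$, then $w_2=0$. Otherwise, iterating along $k=1,2,4,\dots$ gives
\[
(dw_2/w_1)^k\le d^{k}w_{k+1}/w_1\le\chi/(dw_1)
\]
for all these $k$. Hence $dw_2\le w_1$.
\end{proof}

The next lemma is where the assumption on the field enters.

\begin{lemma}\label{lem:four}
Assume either \eqref{pd}, or that $d\le M$, $|J|\le M$ and $\E|h|\le2\delta(M)$ for a sufficiently small $\delta(M)>0$. Then $b^{(4)}\ge0$ on $[0,1]$.
\end{lemma}

\begin{proof}
Sample the pairs $(m_k,x_k)$ from $\zeta_\eps$. Put $u_k=\tanh^{-1}(\vt_km_k)$, $v_k=\tanh^{-1}(\vt_kx_k)$ and $y=h+\sum_kv_k$. Let $\mathfrak h(y)=\log(2\cosh y)-y\tanh y$ be the entropy of a spin with mean $\tanh y$. Then
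\[
\log Z_v(x)=\mathfrak h(y)+\sum_{s=\pm1}\frac{1+sT(x)}2\Big(hs+\sum_k\log\big(\cosh(J_k)(1+\vt_kx_ks)\big)\Big).
\]
The function $Y_v(1+sT(x))$ is affine in each $x_k$. So if we multiply the last sum by $Y_v$ and apply $\E_x$, the $k$th term depends only on the conditional law of $x_k$, and is affine in $\eps$. Also, $\E Y_v\log Z_v(m)$ is constant and the edge term of $\B$ is quadratic in $\eps$. Therefore $b^{(4)}=G^{(4)}$, where
\[
G(\eps)=\E\,Y_v\mathfrak h(y)=\E\Big[\sech\Big(h+\sum_ku_k\Big)\,g\Big(h+\sum_kv_k\Big)\prod_k\frac{\cosh u_k}{\cosh v_k}\Big]
\]
and $g(y)=\mathfrak h(y)\cosh y$. The function $g$ decays exponentially and satisfies $g-g''=\sech$. With $W(t)=1/(2\cosh(\uppi t/2))$, we thus have
\[
\sech y=\int e^{\ii\tau y}W(\tau)\,\dd\tau,\qquad g(y)=\int e^{\ii ty}\frac{W(t)}{1+t^2}\,\dd t.
\]
Define
\[
a_\eps(\tau,t)=\E\,\frac{\cosh u_1}{\cosh v_1}\,e^{\ii(\tau u_1+tv_1)},\qquad\Phi=a_1-a_0.
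\]
Then $a_\eps=a_0+\eps\Phi$, and this function is real because $J$ is symmetric. Moreover $|a_\eps|\le1$, since $\E_x\sech v_1=\E_x(1-\vt_1^2x_1^2)^{1/2}\le\sech u_1$ by Jensen's inequality. Inserting the two Fourier integrals and averaging over the Poisson number of edges gives
\[
G(\eps)=\iint\frac{W(\tau)W(t)}{1+t^2}\,\psi(\tau+t)\,e^{d(a_\eps-1)}\,\dd\tau\,\dd t,
\]
and hence
\begin{equation}\label{G4}
G^{(4)}(\eps)=d^4\iint\frac{W(\tau)W(t)}{1+t^2}\,\psi(\tau+t)\,e^{d(a_\eps-1)}\,\Phi^4\,\dd\tau\,\dd t.
\end{equation}
Under \eqref{pd}, the integrand is nonnegative.

Now consider a weak field. As a function of $z=\tanh v$, the expression $e^{\ii tv}\sech v$ has second derivative $-(1+t^2)e^{\ii tv}\cosh^3v$. Apply Taylor's formula with integral remainder between $\vt m$ and $\vt x$. The linear term vanishes because $\E[x\,|\,m]=m$, and we obtain
\[
\Phi(\tau,t)=-\kappa(1+t^2)\int\cos(\tau u+tv)\,\gamma(\dd u,\dd v)
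\]
for a constant $\kappa\ge0$ and a probability measure $\gamma$ on $[-M,M]^2$. So $|\Phi|\le\kappa(1+t^2)$ everywhere, and $|\Phi|\ge\kappa\cos1$ when $|\tau|+|t|\le1/M$. We also have $\psi(\omega)\ge1-|\omega|\,\E|h|$ and $e^{-2M}\le e^{d(a_\eps-1)}\le1$. Thus \eqref{G4} is at least $d^4\kappa^4(c(M)-C_0\E|h|)$, where $c(M)>0$ and $C_0$ is a universal constant. Take $\delta(M)=c(M)/(2C_0)$.
\end{proof}

\begin{prop}\label{prop:stable}
Suppose that $J$ is bounded, $\chi<\infty$, and one of the assumptions of Lemma \ref{lem:four} holds. Then $\B(\zeta)\le0$ for every $\zeta\in\M(\lambda)$ with $\U\zeta=\zeta$.
\end{prop}

\begin{proof}
The function $b''$ is convex and $b''(0)\le0$. So there is $\eps_0\in[0,1]$ such that $b''\le0$ on $[0,\eps_0]$ and $b''>0$ on $(\eps_0,1]$. Since $b'(0)=0$, we have $b'\le0$ on the first interval. Since $b'(1)=0$, we have $b'\le0$ on the second. Hence $\B(\zeta)=b(1)\le b(0)=0$.
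\end{proof}

\section{Replica symmetric behavior on the tree}\label{sec:tree}

In this section and the next, $J$ is bounded and $\chi<\infty$. We need two inequalities for a function $F$ of a Poisson process with $\sigma$-finite intensity $\varkappa$. Write $F^{+z}$ for its value after the point $z$ is added. The Poincar\'e inequality \cite{LP} states that $\var F\le\E\int(F^{+z}-F)^2\varkappa(\dd z)$. Wu's inequality \cite{Wu} states that, for integrable $F>0$,
\begin{equation}\label{Wu}
\E F\log\frac F{\E F}\le\E\int\Big(F^{+z}\log\frac{F^{+z}}F-F^{+z}+F\Big)\varkappa(\dd z).
\end{equation}

Let $X$ denote $\sigma_o$ on $\TT$, or one of $\sigma_1$, $\sigma_2$, $(\sigma_1,\sigma_2)$ on $\TT^e$, and let $\mu_X$ be its marginal. Let $\mu_X^{+w}$ be the marginal after a new edge, leading to an independent copy of $\TT$, is attached at the vertex $w$. Set
\[
\cD_X=d\,\E\sum_w\sD(\mu_X^{+w}\|\mu_X).
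\]

\begin{lemma}\label{lem:endo}
We have $\cD_X<\infty$, and $m_o$ is a measurable function of the marked tree $\TT$.
\end{lemma}

\begin{proof}
The new edge reweights the measure by a factor $1+\vt m'\sigma_w$, which is bounded above and below. Bounding relative entropy by the chi-square divergence and using Pinsker's inequality, we get
\[
\sD(\mu_X^{+w}\|\mu_X)\le C\,\var\big(\mu(\sigma_w\,|\,X)\big)\le2C\,\sI_\mu(X;\sigma_w).
\]
On $\TT^e$ it is enough to treat the pair. For $w$ on the side of vertex $1$, the conditional mean of $\sigma_w$ given the pair is a function of $\sigma_1$. The root edge does not change this function, and it changes the law of $\sigma_1$ by a bounded factor. So $\cD_X\le C\chi$ in every case.

Given the first $n$ generations, the edges leaving generation $n$ and the magnetizations at their far ends form a Poisson process that determines $m_o$. By the Poincar\'e inequality and the bound above, the expected conditional variance of $m_o$ is at most $C\chi_n$, which tends to zero.
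\end{proof}

Consequently $\mu$ and $\mu^e$ are determined by the marked trees. They do not depend on the choice of the root, since moving the root gives an absolutely continuous law, under which the same recursion holds.

Delete each edge of $\TT$, and each non-root edge of $\TT^e$, independently with probability $1-s$. Let $\TT_s$ and $\TT_s^e$ be the marked components of the root. The spins are still those sampled on the full tree. Define
\[
S(s)=\sH(\sigma_o\,|\,\TT_s)-\frac{ds}2\,\sI(\sigma_1;\sigma_2\,|\,\TT_s^e).
\]
With the expectation taken over the spins as well, let
\[
e_*=\E\log\frac{e^{J\sigma_1\sigma_2}}{Z_e(m)},\qquad v_*=\E\log\frac{\exp(h\sigma_o+\sum_kJ_k\sigma_o\sigma_k)}{Z_v(m)},
\]
where $k$ runs over the children of $o$. Let $\Delta$ be the expected relative entropy of the marginal $\mu^e_{\sigma_1}$ with respect to the law with mean $m_1$. The chain rule and the Mecke formula give $e_*=\sI(\sigma_1;\sigma_2\,|\,\TT^e)+2\Delta$ and $v_*=-\sH(\sigma_o\,|\,\TT)+d(e_*-\Delta)$. It follows that
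\begin{equation}\label{bethe}
v_*=-S(1)+\frac d2e_*,\qquad\cP(\lambda)=S(1)+\E h\sigma_o+\frac d2\,\E J\sigma_1\sigma_2.
\end{equation}

\begin{lemma}\label{lem:thin}
As $\eta\downarrow0$, $S(1-\eta)=S(1)+\frac d2e_*\eta+o(\eta)$.
\end{lemma}

\begin{proof}
Let $s=1-\eta$, and let $\bar\mu_X$ be the conditional expectation of $\mu_X$ given the thinned tree. Thinning increases the conditional entropy of $X$ by $\E\,\sD(\mu_X\|\bar\mu_X)$. We claim that this equals $\eta\cD_X+o(\eta)$.

Given the thinned tree, the deleted edges at its vertices, together with their subtrees, form a Poisson process of rate $d\eta$ per vertex. Applying \eqref{Wu} to each coordinate of $\mu_X$ and summing gives the upper bound $\eta\cD_X$. In particular, $\bar\mu_X\to\mu_X$ in probability.

For the lower bound, restrict to the event that exactly one point of this process is attached within depth $n$. By the Mecke formula,
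\[
\E\,\sD(\mu_X\|\bar\mu_X)\ge d\eta\,\E\Big[\mathbf 1_A\sum_{|w|\le n}\sD(\mu_X^{+w}\|\bar\mu_X)\Big],
\]
where $A$ is the event that no point is attached there. Divide by $\eta$, apply Fatou's lemma, and let $n\to\infty$. This proves the claim.

Let $\kappa=\E\sum_w\sD(\mu^{+w}_{\sigma_1}\|\mu_{\sigma_1})$ on $\TT^e$, with the sum restricted to the side of vertex $2$. An edge attached on the side of vertex $1$ does not change the law of $\sigma_2$ given $\sigma_1$, and vice versa. Hence
\[
\cD_{\sigma_1}+\cD_{\sigma_2}-\cD_{(\sigma_1,\sigma_2)}=2d\kappa.
\]
Separating the term $w=o$ and using the Mecke formula for the others gives $\cD_{\sigma_o}=d\Delta+d^2\kappa$. Therefore
\[
\frac{S(1-\eta)-S(1)}\eta\longrightarrow d\Delta+d^2\kappa-\frac d2\cdot2d\kappa+\frac d2\,\sI(\sigma_1;\sigma_2\,|\,\TT^e)=\frac d2e_*.\qedhere
\]
\end{proof}

\section{Free energy of the dilute model}\label{sec:fe}

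This section is devoted to the following lower bound.

\begin{theorem}\label{thm:lower}
Suppose that $J$ is bounded, $\chi<\infty$, and $\B(\zeta)\le0$ for every $\zeta\in\M(\lambda)$ with $\U\zeta=\zeta$. Then $\liminf_N\E F_N\ge\cP(\lambda)$.
\end{theorem}

The proof has four steps. We construct a graph together with a spin configuration that has the replica symmetric energy and entropy. We then identify the law of an added edge or vertex. A cavity computation shows that the graph is close in relative entropy to the true one, and concentration finishes the argument.

\subsection{The planted model}

Fix an increasing sequence of finite partitions of $\R$ that generates the Borel sets, and fix an integer $R$. The \emph{rounded} value of a field or coupling is its cell in the $R$th partition. Each edge has two \emph{ends}, and each end is attached to a \emph{half-edge} of a vertex.

The \emph{view} of order $0$ of a half-edge is empty. The view of order $l+1$ of a half-edge at $i$ consists of the rounded field at $i$ and a multiset. This multiset records, for each other half-edge at $i$, the rounded coupling and the view of order $l$ of the opposite half-edge. If there are more than $R$ other half-edges, the view is the symbol $*$ instead. The \emph{type} of a half-edge, and of the end attached to it, consists of the rounded coupling, its own views of order at most $R$, and those of the opposite half-edge. There are finitely many types. The \emph{profile} of a vertex is its rounded field together with the types of its half-edges. The profile of an edge is the pair of types of its ends.

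List the edges, and the half-edges at each vertex, in random order. A graph with rounded marks is then encoded by the collection $\cS$ of its profiles and a type-preserving bijection $\Pi$ from ends to half-edges. By induction on the order of the views, any other type-preserving bijection gives a graph with the same profiles. So for the graph in \eqref{ham}, $\Pi$ is uniform given $\cS$. It has $\prod_cn_c!$ possible values, where $n_c$ is the number of ends of type $c$.

The planted pair $(G,\sigma)$ is generated as follows.
\begin{enumerate}
\item Sample $\cS$ from the graph in \eqref{ham}, conditioned to have $\lfloor dN/2\rfloor$ edges.
\item Independently for each vertex, sample its spin from the law of $\sigma_o$ given that the root of $\TT$ has the same profile. Independently for each edge, sample spins for its two ends from the law of $(\sigma_1,\sigma_2)$ given the profile of the root edge of $\TT^e$. Call a pair (type, spin) a \emph{color}.
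\item Flip as few end spins as possible, chosen at random, so that each color has as many ends as half-edges. Let $\Pi$ be a uniform color-preserving bijection.
\item Sample the fields and couplings independently, given their rounded values.
\end{enumerate}

We record a standard estimate. By coupling the exploration of the graph with $\TT$ and using the Efron--Stein inequality, the number of occurrences of any colored profile is within $O(\sqrt N)$ in $L^1$ of the value predicted by the tree, uniformly over profiles. Up to ordering, only polylogarithmically many profiles have degree at most $\log N$, and larger degrees are negligible. So the sum of all these deviations, weighted by degree, is $O(N^{2/3})$ in $L^1$. By the Mecke formula, the predicted frequency of a color is the same for ends and half-edges. Hence step 3 flips $O(N^{2/3})$ spins on average.

For $n\le N$ and $0<s\le1$, let $G^{n,s}$ be obtained by restricting $G$ to $[n]$ and keeping each edge with probability $s$. Let $P^{n,s}$ be the law of the graph in \eqref{ham} after the same operation. We call it the \emph{null} law. With $\#$ denoting the counting measure on spins, define
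\[
\cJ_N(n,s)=\sD\big((G^{n,s},\sigma_{[n]})\,\big\|\,P^{n,s}\otimes\#\big),\qquad\cK_N(n,s)=\sD\big(G^{n,s}\,\big\|\,P^{n,s}\big).
\]
The densities depend only on the rounded marks, so these quantities are finite sums. The planted law is exchangeable in the vertices, and its fields are i.i.d.\ copies of $h$.

\begin{lemma}\label{lem:plant}
Fix $r,s\in(0,1]$.
\begin{enumerate}
\item If $n/N\to r$ and $s_N\to s$, then $(G^{n,s_N},\sigma_{[n]})$ converges locally in probability to a random tree that depends only on $R$ and $rs$. As $R\to\infty$, the law of each finite neighborhood in this tree converges in total variation to the corresponding law for $(\TT_{rs},\sigma)$.
\item We have
\[
\limsup_{R\to\infty}\limsup_{N\to\infty}\frac{\cJ_N(N,1)}N\le-S(1),\qquad\liminf_{R\to\infty}\liminf_{N\to\infty}\frac{\cJ_N(N,s)}N\ge-S(s).
\]
\item If $n=rN+O(1)$ and $s_N=s+O(1/N)$, then for fixed $R$,
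\[
\cJ_N(n,s_N)=\cJ_n(n,rs)+o(N),\qquad\cK_N(n,s_N)=\cK_n(n,rs)+o(N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. The pair $(G,\sigma)$ is a configuration model with finitely many colors and convergent profile frequencies. It therefore converges locally in probability to the associated multitype branching tree. The same construction without spins gives the null graph, whose limit is $\TT$. Let $q$ denote the conditional laws of the spins given the profiles. Relative to $\TT\otimes\#$, a finite neighborhood in the planted limit has density
\[
\prod_wq(\sigma_w\,|\,\text{profile of }w)\prod_{e=ww'}\frac{q(\sigma_w,\sigma_{w'}\,|\,\text{profile of }e)}{q(\sigma_w\,|\,\text{profile of }e)\,q(\sigma_{w'}\,|\,\text{profile of }e)}.
\]
As $R\to\infty$, the profiles generate the whole marked tree. By Lemma \ref{lem:endo} and martingale convergence, each factor converges to the corresponding marginal of $\mu$. By the Markov property, the product converges to the law of the spins under $\mu$, and Scheff\'e's lemma applies. Locally, restriction and thinning amount to keeping each edge with probability $rs$.

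2. Let $S_R(s)$ be defined like $S(s)$, but conditioning only on the profile of the root in $\TT_s$ and in $\TT_s^e$. Then $S_R(s)\to S(s)$ by martingale convergence. Let $\tau$ be the spins at the ends, read from $\sigma$ through $\Pi$, and let $n_{c,\pm}$ be the color counts. For the planted law, conditioning on the number of edges costs $O(\log N)$ in relative entropy, so
\[
\cJ_N(N,1)\le\E\sum_c\log n_c!-\sH(\sigma,\Pi\,|\,\cS)+O(\log N)=\E\sum_c\log\binom{n_c}{n_{c,+}}-\sH(\sigma,\tau\,|\,\cS)+O(\log N).
\]
The flips in step 3 change the last entropy by $o(N)$, and before them the variables are conditionally independent. By Stirling's formula, the right side is $-NS_R(1)+o(N)$.

For the lower bound, fix $R'\le R$ and encode $G^{N,s}$ by its own profiles $\cS'$ and bijection $\Pi'$, defined with the parameter $R'$. Define $\tau$ and the color counts for this encoding. The chain rule gives $\cJ_N(N,s)\ge\E\sum_c\log n_c!-\sH(\sigma,\Pi'\,|\,\cS')$. Given $\cS'$, $\sigma$ and $\tau$, there are at most $\prod_cn_{c,+}!\,n_{c,-}!$ bijections. Hence
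\[
\cJ_N(N,s)\ge\E\sum_c\log\binom{n_c}{n_{c,+}}-\sH(\sigma\,|\,\cS')-\sH(\tau\,|\,\cS').
\]
Bound the two entropies by the sums, over vertices and edges, of the entropies given their own profiles. By part 1, the resulting bound divided by $N$ tends to $-S_{R'}(s)$ as $N\to\infty$ and then $R\to\infty$. Finally, let $R'\to\infty$.

3. Both graphs can be generated in the same way. One lists the $n$ colored vertex profiles and the colored profiles of the retained edges, attaches the ends to half-edges by a uniform color-preserving injection, and discards the unused half-edges. In both cases the lists contain $n$ vertices and about $dr^2sN/2$ edges, in the proportions predicted by the tree, up to $O(N^{2/3})$ entries in $L^1$. For the restricted graph, this follows from exchangeability and the concentration of counts under a uniform bijection.

Two uniform injections whose domains and ranges differ in $k$ elements can be coupled so that they differ in $O(k)$ places. Thus the two graphs can be coupled to differ in $O(N^{2/3})$ edges, rounded marks and spins on average. There are at most $dN/2$ edges. So $k$ such changes can be described by $O((k+1)\log N)$ bits, and they alter the logarithm of the null probability by $O(k\log N)$. The two null intensities have ratio $1+O(1/N)$. Both the entropies and the expected null log-probabilities therefore differ by $o(N)$.
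\end{proof}

\subsection{The law of an added edge or vertex}

Let $a=1-\eta$ with $\eta>0$ small, and set
\[
n_0=\lfloor a^2N\rfloor,\qquad n_1=\lfloor aN\rfloor,\qquad s_n=an_0/n.
\]
We consider the systems $(G^{n,s},\sigma_{[n]})$ with $n_0\le n<n_1$ and $s=s_{n+1}$, which we abbreviate to $(G,\sigma)$. They all have mean degree $da^3+O(1/N)$.

We need two more integer parameters, $L$ and $\ell_0$. For a vertex $i$, let $\hat m_i$ be the conditional expectation of $m_o$ given the first $L$ generations of $\TT$, evaluated on the neighborhood of $i$ in $G$. We set $\hat m_i=0$ if that neighborhood is not a tree. The parameter $\ell_0$ will bound the number of revealed spins. For the rest of this section, $o(1)$ denotes a quantity that vanishes, uniformly in $n$, in the iterated limit
\[
N\to\infty,\quad\text{then }R\to\infty,\quad\text{then }\eta\to0,\quad\text{then }L\to\infty,\quad\text{then }\ell_0\to\infty.
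\]

Let $f$ be the density of $(G,\sigma)$ with respect to $P^{n,s}\otimes\#$. Let $e$ be an independent edge with uniform endpoints $i,j\in[n]$ and coupling $J$, and put
\[
\rho_e=f(G+e,\sigma)/f(G,\sigma).
\]
Next, let $y$ consist of the field $h$ at the vertex $n+1$ and the edges that this vertex adds to $G$. Let $\rho_v=\rho_v(y,\sigma_{n+1})$ be the planted conditional density of $(y,\sigma_{n+1})$ given $(G,\sigma)$, relative to the null law of $y$ times $\#$. In expectations involving $\rho_v$, we sample $y$ independently from its null law and sum over $\sigma_{n+1}$. Then
\begin{equation}\label{incr}
\partial_s\cJ_N(n,s)=\frac{dn^2}{2N}\,\E\phi(\rho_e),\qquad\cJ_N(n+1,s)-\cJ_N(n,s)=\E\rho_v\log\rho_v.
\end{equation}
The second identity is the chain rule. The first follows by differentiating a finite sum, since the law $Q_s$ of the thinned edge counts $\xi$ satisfies $s\partial_sQ_s(\xi)=\sum_e\big(\xi_eQ_s(\xi)-(\xi_e+1)Q_s(\xi+e)\big)$.

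Both quantities in \eqref{incr} are nondecreasing in $n$ and $s$. For the first, $\rho_e$ in a smaller system is a conditional expectation of $\rho_e$ in a larger one, and $\phi$ is convex and nonnegative. For the second, this is the data processing inequality combined with exchangeability.

We compare $\rho_e$ and $\rho_v$ with
\[
\hat\rho_e=\frac{e^{J\sigma_i\sigma_j}}{Z_e(\hat m_i,\hat m_j)},\qquad\hat\rho_v=\frac{\exp(h\sigma_{n+1}+\sum_kJ_k\sigma_{n+1}\sigma_{i_k})}{Z_v((\hat m_{i_k})_k)},
\]
where the $i_k$ are the neighbors of $n+1$. Loops at $n+1$ have vanishing probability and are ignored in $\hat\rho_v$. Write $\delta(\rho,\rho')=\rho\log(\rho/\rho')-\rho+\rho'\ge0$.

\begin{lemma}\label{lem:balance}
We have $\E\,\delta(\rho_e,\hat\rho_e)=o(1)$ and $\E\,\delta(\rho_v,\hat\rho_v)=o(1)$.
\end{lemma}

\begin{proof}
Since $s\le a$, monotonicity and Lemmas \ref{lem:plant} and \ref{lem:thin} give
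\[
\frac{dn^2}{2N^2}\,\E\phi(\rho_e)\le\frac{\cJ_N(N,1)-\cJ_N(N,a)}{\eta N}\le\frac{S(a)-S(1)}\eta+o(1)=\frac d2e_*+o(1).
\]
Thus $\E\phi(\rho_e)\le e_*+o(1)$. In the same way, using $\cJ_N(n_1,1)=\cJ_{n_1}(n_1,a)+o(N)$ and \eqref{bethe},
\begin{equation}\label{vbound}
\E\rho_v\log\rho_v\le\frac{\cJ_N(N,1)-\cJ_N(n_1,1)}{N-n_1}\le\frac{aS(a)-S(1)}\eta+o(1)=v_*+o(1).
\end{equation}

After weighting by $\rho_e$, the graph $G+e$ has the planted law biased by its number of edges, which is concentrated, and $e$ is a uniformly chosen edge of it. After weighting by $\rho_v$, the vertex $n+1$ is a typical vertex of the planted graph on $[n+1]$. Lemmas \ref{lem:plant}(1) and \ref{lem:endo} therefore give
\[
\E\rho_e\log\hat\rho_e=e_*+o(1),\qquad\E\rho_v\log\hat\rho_v=v_*+o(1).
\]
Without weighting, the new edges land on independent uniform vertices. The pairs $(\hat m_i,\sigma_i)$ at these vertices converge to independent copies of $(m_o,\sigma_o)$, so $\E\hat\rho_e=1+o(1)$ and $\E\hat\rho_v=1+o(1)$.

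These limits may be taken because $\log\hat\rho_e$ is bounded, $\hat\rho_v\le e^{CD}$ and $|\log\hat\rho_v|\le2|h|+C(1+D)$. Here $D$ is the degree of $n+1$, which has bounded exponential moments under both laws. The lemma follows from $\E\rho_v=1$ and the identity $\delta(\rho,\hat\rho)=\phi(\rho)-1-\rho\log\hat\rho+\hat\rho$.
\end{proof}

\subsection{The cavity computation}

Let $\ell$ be uniform on $\{0,\dots,\ell_0-1\}$ and independent of everything else. Let $\la\cdot\ra$ be the planted conditional expectation given $G$, $\ell$ and $\sigma_1,\dots,\sigma_\ell$. Put
\[
\bar\rho_e=\la\rho_e\ra,\qquad\bar\rho_v=\Big\la\sum_{\sigma_{n+1}}\rho_v\Big\ra,\qquad x_i=\la\sigma_i\ra,\qquad\zeta_n=\frac1n\sum_{i\le n}\delta_{(\hat m_i,x_i)}.
\]

\begin{lemma}\label{lem:cavity}
We have $\E\phi(\bar\rho_v)-\frac d2\,\E\phi(\bar\rho_e)\le o(1)$.
\end{lemma}

\begin{proof}
We first recall the pinning argument \cite{Mon,CKPZ}. For a fixed set $A$ of vertices outside $[\ell_0]$, the chain rule gives $\sum_{\ell<\ell_0}\sI(\sigma_{\ell+1};\sigma_A\,|\,G,\sigma_{[\ell]})\le|A|\log2$. By exchangeability and Pinsker's inequality, any fixed number of uniformly chosen spins are therefore independent under $\la\cdot\ra$, up to an expected error $o(1)$ in total variation.

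Since $\delta$ is jointly convex and homogeneous, Lemma \ref{lem:balance} remains true after averaging both arguments with $\la\cdot\ra$ and summing over $\sigma_{n+1}$. By Pinsker's inequality, the two arguments are also close in $L^1$. The averages of $\hat\rho_e$ and $\hat\rho_v$ have logarithms bounded by $C$ and $CD$, respectively. Using $\phi(\rho)-\phi(\rho')=\delta(\rho,\rho')+(\rho-\rho')\log\rho'$, we may thus replace $\bar\rho_e$ and $\bar\rho_v$ by these averages. By pinning, the averages are close to $Y_e$ and $Y_v$ computed from independent samples of $\zeta_n$. Hence
\[
\E\phi(\bar\rho_v)-\frac d2\,\E\phi(\bar\rho_e)=\E\B(\zeta_n)+o(1).
\]
The functional $\B$ is continuous on the compact space of probability measures on $[-1,1]^2$. Take any sequence of parameters along which all errors vanish and $\zeta_n$ converges in law to a random measure $\zeta$. It suffices to show that $\zeta\in\M(\lambda)$ and $\U\zeta=\zeta$ almost surely.

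For continuous $g$, Lemma \ref{lem:plant}(1) gives $\int g(m)\,\dd\zeta_n\to\int g\,\dd\lambda$ and
\[
\int g(m)x\,\dd\zeta_n=\Big\la\frac1n\sum_ig(\hat m_i)\sigma_i\Big\ra\longrightarrow\int g(m)m\,\lambda(\dd m)
\]
in $L^1$. So $\zeta\in\M(\lambda)$.

For the fixed point equation, consider the planted system on $[n+1]$ with the same $s$ and $\ell$, and denote its quantities by primes. Only a bounded expected number of the $\hat m_i$ change. By Pinsker's inequality, exchangeability, the chain rule and \eqref{vbound},
\[
\frac1n\sum_{i\le n}\E(x_i'-x_i)^2\le\frac2{\ell_0}\,\sI(\sigma_{[n]};y\,|\,G)\le\frac2{\ell_0}\big(v_*+\log2+o(1)\big).
\]
So $\zeta'_{n+1}$ and $\zeta_n$ are close in the weak topology, in probability. Let $g$ be Lipschitz on $[-1,1]^2$, and let $\Psi$ be a continuous function of a measure. The unrevealed vertices are exchangeable, so
\[
\E\,\Psi(\zeta_n)g(\hat m'_{n+1},x'_{n+1})=\E\,\Psi(\zeta_n)\int g\,\dd\zeta_n+o(1).
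\]
We compute the left side in a second way. Given $G$ and the revealed spins, the planted law of $y$ has density $\bar\rho_v$, and $\bar\rho_vx'_{n+1}=\la\sum_{\sigma_{n+1}}\sigma_{n+1}\rho_v\ra$. By Lemma \ref{lem:balance} and pinning, these two quantities are within $o(1)$ in $L^1$ of $Y_v$ and $Y_vT(x)$. By local convergence, $\hat m'_{n+1}-T(\hat m)\to0$ in probability. Thus the left side also equals $\E\,\Psi(\zeta_n)\int g\,\dd(\U\zeta_n)+o(1)$. In the limit,
\[
\E\,\Psi(\zeta)\int g\,\dd(\U\zeta-\zeta)=0
\]
for all $g$ and $\Psi$. Choosing $\Psi(\zeta)=\int g\,\dd(\U\zeta-\zeta)$ shows that $\U\zeta=\zeta$ almost surely.
\end{proof}

\begin{lemma}\label{lem:K}
We have $\limsup_{n\to\infty}\cK_n(n,a^3)/n=o(1)$.
\end{lemma}

\begin{proof}
Let $\bar\cK(n,s)$ be the relative entropy of $(G^{n,s},\sigma_{[\ell]})$ with respect to $P^{n,s}\otimes\#$, averaged over $\ell$. It differs from $\cK_N(n,s)$ by at most $\ell_0\log2$. It satisfies \eqref{incr} with $\bar\rho_e$ and $\bar\rho_v$ in place of $\rho_e$ and $\rho_v$, and it is convex in $s$. Since $(s_n-s_{n+1})n^2/N=a^3+O(1/N)$, Lemma \ref{lem:cavity} gives
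\[
\bar\cK(n+1,s_{n+1})-\bar\cK(n,s_n)\le\E\phi(\bar\rho_v)-(s_n-s_{n+1})\frac{dn^2}{2N}\,\E\phi(\bar\rho_e)\le o(1).
\]
Sum over $n_0\le n<n_1$ and apply Lemma \ref{lem:plant}(3) at both endpoints. With $k(n)=\cK_n(n,a^3)$, we obtain
\[
k(n_1)\le k(n_0)+(n_1-n_0)\,o(1)+o(N),
\]
where $o(N)$ refers to $N\to\infty$ with the other parameters fixed. The number $\kappa=\limsup_nk(n)/n$ is finite, because $k(n)\le\cJ_n(n,1)+n\log2=O(n)$. As $N$ varies, $n_1$ takes every large integer value. Hence $a\kappa\le a^2\kappa+(a-a^2)\,o(1)$, that is, $\kappa\le o(1)$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Now let $G=G^{N,a^3}$, and let $Z(G)$ be its partition function. By monotonicity and Lemma \ref{lem:plant}(2),
\[
\sH(\sigma\,|\,G)=\cK_N(N,a^3)-\cJ_N(N,a^3)\ge-\cJ_N(N,1)\ge N(S(1)-o(1)).
\]
By Lemma \ref{lem:plant}(1), the planted expectation of $H_N(\sigma)/N$ is $\E h\sigma_o+\frac d2\E J\sigma_1\sigma_2+o(1)$. The Gibbs variational principle and \eqref{bethe} therefore give, under the planted law,
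\[
\E\log Z(G)\ge N(\cP(\lambda)-o(1)).
\]

The fields have the same law in the planted and null models. Given the fields, the null edges form a Poisson process of total intensity at most $dN/2$, and each edge changes $\log Z$ by a bounded amount. Conditioning on the number of edges and applying Azuma's inequality shows that the centered log-Laplace transform of $\log Z$ at $t\in(0,1]$ is at most $Ct^2N$. By the entropy inequality, the planted mean of $\log Z$ exceeds its null mean by at most $\cK_N(N,a^3)/t+CtN$. Restoring the deleted edges changes the null mean by $O(\eta N)$. By Lemma \ref{lem:K}, we conclude that $\liminf_N\E F_N\ge\cP(\lambda)-Ct$ for every $t\in(0,1]$, which proves the theorem.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first relate $\chi$ to the de Almeida--Thouless condition.

\begin{lemma}\label{lem:chi}
If $J$ is bounded and $\Lambda(\lambda)<1$, then $\chi<\infty$.
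\end{lemma}

\begin{proof}
For $n\ge1$, let $K(\sigma_0,\sigma_n)$ be the joint law of the end spins in \eqref{chain} when $m_0$ and $m_n$ are set to zero. Flipping an end spin changes the weight by a bounded factor, so all four entries of $K$ are bounded below. Restore $m_0$ and $m_n$, and put $V=(1-m_0^2)(1-m_n^2)$. Up to bounded factors,
\[
|\cov(\sigma_0,\sigma_n)|\asymp V|\det K|,\qquad\var(\sigma_0)\var(\sigma_n)\asymp V.
\]
The mutual information of two spins is at most their squared correlation coefficient, so $\sI(\sigma_0;\sigma_n)\le C(\det K)^2$. Since $V$ is independent of $K$, it follows that $\chi_n\le Cd^n\,\E\,\cov(\sigma_0,\sigma_n)^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
In view of Propositions \ref{prop:min} and \ref{prop:nec}, it remains to prove statement 2. Let $\lambda$ be any fixed point with $\Lambda(\lambda)\le1$. We reduce to bounded couplings and strict inequality by replacing some edges with fields.

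Fix $t<1$ and $M'<\infty$. Call an edge \emph{cut} if $|J|>M'$ or if an independent coin with success probability $t$ fails. Consider the model with mean degree $d'=d\,\P(\text{not cut})$, with the law of $J$ conditioned on $|J|\le M'$, and with the field
\[
h'=h+\sum_{k\le\pi(d),\ k\text{ cut}}\tanh^{-1}(\vt_km_k).
\]
Then $\lambda$ is a fixed point for the new model as well, and its stability parameter there is at most $t\Lambda(\lambda)<1$. So $\chi<\infty$ in the new model by Lemma \ref{lem:chi}.

The added field is a symmetric compound Poisson variable, whose characteristic function is positive. Hence \eqref{pd} is preserved. In the setting of Theorem \ref{thm2}, we have $\E|h'|\le2\delta(M)$ for $M'=M$ and $t$ close to one. Proposition \ref{prop:stable} and Theorem \ref{thm:lower} thus apply to the new model.

Passing between the two models changes both $\E F_N$ and $\cP(\lambda)$ by at most $Cd\,\E|J|\mathbf 1_{\text{cut}}$. Letting $t\uparrow1$ and $M'\to\infty$ gives $\liminf_N\E F_N\ge\cP(\lambda)$, and \eqref{FL} gives the matching upper bound. Finally, $\E|F_N-\E F_N|\to0$, by truncating $J$ and $h$ and applying the Efron--Stein inequality.
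\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
The first statement follows from \eqref{covformula} and $|\partial_yu|\le|\vt|$. For the second, note that $\int(\partial_yu)^2\dd y\le\int|\partial_yu|\,\dd y=2|J|$. Given the preceding terms of the chain, $y_k$ has a density bounded by $1/(s\sqrt{2\uppi})$. We may therefore integrate the factors in the square of \eqref{covformula} one at a time.

For the third statement, switching on the field changes $\E F_N$ and $\min\cP$ by at most $\E|h|$, so we may take $h=0$. If $\lambda=\delta_0$, then $\Lambda(\lambda)=d\,\E\vt^2>1$ and Proposition \ref{prop:nec} applies. Otherwise, use \eqref{FL} with $x_k=\eps_km_k$ for independent uniform signs $\eps_k$. As $\gamma\downarrow0$, the bound equals
\[
\cP(\lambda)+\frac\gamma2\Big(\E\var_x\log Z_v(x)-\frac d2\,\E\var_x\log Z_e(x)\Big)+o(\gamma).
\]
The function $\log Z_v(x)$ is even in the signs, so its nonconstant Walsh components have degree at least two. Its variance is thus at most half its total influence. By \eqref{add} and the Mecke formula, the expected total influence is
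\[
d\,\E\big(\tanh^{-1}(\vt m_1m_2)\big)^2=d\,\E\var_x\log Z_e(x).
\]
The inequality is strict with positive probability. Indeed, for a star with four edges and $u_k=\tanh^{-1}(\vt_km_k)$, formula \eqref{logcosh} shows that the coefficient of $\eps_1\eps_2\eps_3\eps_4$ is
\[
-\int_\R\frac{\prod_{k\le4}\sin(\omega u_k)}{2\omega\sinh(\uppi\omega/2)}\,\dd\omega.
\]
This is nonzero when all four $u_k$ are close to the same nonzero point of their support. So the coefficient of $\gamma$ is negative, and $\limsup_N\E F_N<\cP(\lambda)$.
\end{proof}

\end{document}
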